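\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\B}{\mathbf B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[An Osserman type theorem for minimal hypersurfaces]
{An Osserman type theorem for minimal hypersurfaces via Gauss maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete embedded minimal hypersurface in $\R^4$ with Euclidean volume growth. We prove that if $M$ is simply connected and not a hyperplane, then its Gauss image is dense in $\RP^3$. For arbitrary topology, if the Gauss image avoids a neighborhood of a single non-contractible loop, then $M$ is a hyperplane or the $O(2)\times O(2)$-invariant hypersurface asymptotic to the Clifford cone. In every dimension, such an $M$ is a hyperplane if $b_1(M)=0$ and its Gauss image avoids a neighborhood of a great sphere of codimension two.
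\end{abstract}

\maketitle

\section{Introduction}

Entire minimal graphs in $\R^{n+1}$ are affine for $n\le7$ (see Simons \cite{Si}), and Bombieri-De Giorgi-Giusti \cite{BDG} showed that this fails for $n\ge8$. For $n=2$, Nirenberg conjectured that much less than the graph property is needed: a complete simply connected minimal surface in $\R^3$ whose Gauss image is not dense should be a plane. Osserman \cite{O} proved the conjecture. Later Xavier \cite{X} and Fujimoto \cite{Fu} showed that a complete nonflat minimal surface omits at most six, and then at most four, normal directions. These proofs use that the Gauss map is holomorphic.

For $n\ge3$ the Gauss map is only harmonic \cite{RV}, and the known theorems need a large omitted set. If the Gauss image lies in an open hemisphere, then the hypersurface is stable, and in $\R^4$ it is flat by Chodosh-Li \cite{CL}. Solomon \cite{So} proved flatness for area-minimizing hypersurfaces whose regular part has vanishing first Betti number and whose normals stay away from a great sphere $\Sp^{n-2}\subset\Sp^n$. Jost-Xin-Yang \cite{JXY} treated hypersurfaces which need not minimize area. They enlarged the omitted set to a closed half-equator, and assumed Euclidean volume growth and a Neumann-Poincar\'e inequality. Ding \cite{D} removed the last assumption.

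Throughout, hypersurfaces are smooth, connected and without boundary, and $n\ge3$. Euclidean volume growth means $\cH^n(M\cap\B_R)\le CR^n$ for all $R$, where $\B_R=\B_R(0)$ and $\B_R(p)$ is the open ball in $\R^{n+1}$ of radius $R$ about $p$.

\begin{theorem}[Ding \cite{D}]\label{Ding}
Hyperplanes are the only oriented complete embedded minimal hypersurfaces of $\R^{n+1}$ which have Euclidean volume growth and whose unit normals keep a positive distance from a closed half-equator of $\Sp^n$.
\end{theorem}

The proof uses strictly convex functions on the Gauss image. That method cannot go further, because the complement of a half-equator is a maximal convex supporting set \cite{JXY}.

In this paper we show that in $\R^4$ the conclusion of Nirenberg and Osserman itself holds. We view the Gauss map as a map into $\RP^n$, sending a point to its normal line.

\begin{theorem}\label{main}
Let $M$ be a complete embedded minimal hypersurface in $\R^4$ with Euclidean volume growth. Assume that $M$ is simply connected, or more generally that $b_1(M)=0$. If the Gauss image of $M$ is not dense in $\RP^3$, then $M$ is a hyperplane.
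\end{theorem}

Thus it suffices to omit arbitrarily small neighborhoods of two antipodal points of $\Sp^3$. None of the hypotheses can be dropped. The products of a line with the catenoid, Enneper's surface and the helicoid all have Gauss image in a projective plane. They violate only the assumption on $b_1$, on embeddedness and on volume growth, respectively. The three-dimensional catenoid has $b_1=0$ and dense Gauss image, and its product with a line shows that the theorem fails in $\R^5$. We do not decide whether a neighborhood of one oriented normal would suffice. For rigidity in $\R^4$ from topology combined with confinement to a slab or half-space, see Aryan-McWeeney \cite{AM}.

The next two theorems need no topological assumption. We call $M\subset\R^4$ \emph{asymptotically conical} if each tangent cone at infinity is the cone, with multiplicity one, over a smooth closed embedded minimal surface of $\Sp^3$, called its link.

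\begin{theorem}\label{dichotomy}
Let $M$ be a complete embedded minimal hypersurface in $\R^4$ with Euclidean volume growth. If the closure of its Gauss image contains no projective plane, then $M$ is asymptotically conical, it has one end and finite topology, and each link has genus $b_1(M)$.
\end{theorem}

The normals of a link of positive genus form a branched minimal surface \cite{L}. So the closure of the Gauss image of any nonflat $M$ as above, whether or not it contains a projective plane, contains a closed branched minimal surface.

Up to similarities, there is exactly one smooth $O(2)\times O(2)$-invariant minimal hypersurface $\Sigma\subset\R^4$ asymptotic with multiplicity one to the cone over the Clifford torus (see \cite{A,Ma}). It is embedded and diffeomorphic to $\Sp^1\times\R^2$.

\begin{theorem}\label{loop}
Let $M$ be a complete embedded minimal hypersurface in $\R^4$ with Euclidean volume growth. The Gauss image of $M$ omits a neighborhood of some non-contractible loop in $\RP^3$ if and only if $M$ is a hyperplane or is similar to $\Sigma$.
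\end{theorem}

In particular, these are the only examples whose normals stay away from a great circle. In all dimensions we obtain Solomon's conclusion without area minimization.

\begin{theorem}\label{alldim}
Let $M$ be a complete embedded minimal hypersurface in $\R^{n+1}$ with Euclidean volume growth, whose unit normal $\nu$ omits a neighborhood of a great sphere $\Sp^{n-2}\subset\Sp^n$. Then either $M$ is a hyperplane, or $M$ is diffeomorphic to $\Sp^1\times\R^{n-1}$ and $\nu(M)$ meets every half-equator bounded by $\Sp^{n-2}$.
\end{theorem}

This contains Theorem \ref{Ding}. The second alternative occurs for $\Sigma\times\R^{n-3}$.

The main difficulty is that tangent cones may have higher multiplicity. The sheeting theorems of Schoen-Simon \cite{SS} and Ding \cite{D} deal with this by stability and by subharmonic functions of the normal, and in general neither is available here. We use instead that an omitted direction makes $M$ a product, in which paths can be pushed into a slice at bounded speed. The points where sheets are joined can then be counted by intersection numbers in a two-dimensional slice. The outcome resembles the compactness theorem of Choi-Schoen \cite{CS}, although the slices are not minimal. In $\R^4$ it leads to a sheeting theorem under an optimal condition on the Gauss image (Theorem \ref{sheeting}).

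\section{Slices and limits of minimal hypersurfaces}

Let $K=-K$ be a compact subset of $\Sp^n$, and let $\La\ge1$. Denote by $\cM(K,\La)$ the set of properly embedded minimal hypersurfaces $M\subset\R^{n+1}$ whose unit normals lie in $K$ and which satisfy
\begin{equation}\label{area}
\cH^n(M\cap\B_r(p))\le\La\omega_nr^n\qquad\text{for all }p\in\R^{n+1},\ r>0.
\end{equation}
This set is invariant under translations and dilations. A complete embedded minimal hypersurface $M$ with Euclidean volume growth is proper, since each intrinsic unit ball has volume at least $\omega_n$. Hence it has a unit normal field $\nu$. By the monotonicity formula, $M\in\cM(K,\La)$ for some $\La$, with $K$ the closure of $\nu(M)\cup-\nu(M)$. We write $X$ for the position vector and $A$ for the second fundamental form.

Call a nonzero linear subspace $L\subset\R^{n+1}$ \emph{free} if $L\cap K=\emptyset$. For such $L$, let $y:\R^{n+1}\to L$ be the orthogonal projection, and fix $\de\in(0,1]$ with $|\nu-y(\nu)|\ge\de$ for all $\nu\in K$. The \emph{slice} of a set $S\subset\R^{n+1}$ at $\xi\in L$ is $S^\xi=S\cap y^{-1}(\xi)$. The first lemma is a quantitative form of Ehresmann's fibration argument.

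\begin{lemma}\label{product}
Let $M\in\cM(K,\La)$, let $L$ be free and let $\xi\in L$. There is a smooth retraction $\pi_\xi:M\to M^\xi$ such that $(\pi_\xi,y):M\to M^\xi\times L$ is a diffeomorphism and
\begin{equation}\label{speed}
|\pi_\xi(p)-p|\le\de^{-1}|y(p)-\xi|\qquad\text{for all }p\in M.
\end{equation}
\end{lemma}
\begin{proof}
Put $\nu'=\nu-y(\nu)$. For $u\in L$ the vector field
\begin{equation}\label{field}
Y_u=u-\lan u,\nu\ran\,\nu'/|\nu'|^2
\end{equation}
is tangent to $M$, and satisfies $y(Y_u)=u$ and $|Y_u|\le|u|/\de$. So its flow is complete. Let $\pi_\xi(p)$ be the image of $p$ under the time one flow of $Y_u$ with $u=\xi-y(p)$. The inverse of $(\pi_\xi,y)$ sends $(q,\xi')$ to the image of $q$ under the time one flow of $Y_{\xi'-\xi}$.
\end{proof}

Let $M_i\in\cM(K,\La)$. After passing to a subsequence, $M_i$ converges to a stationary integral varifold $V$, whose tangent hyperplanes have normals in $K$. By a diagonal argument we may also assume that there is a closed set $Z\subset\spt V$ with the following two properties. The curvature of $M_i$ is locally uniformly bounded outside $Z$, and each $z\in Z$ is the limit of points $p_i\in M_i$ with $|A|(p_i)\to\infty$. We then write $M_i\to(V,Z)$ and call $(V,Z)$ a \emph{limit}. The pair $(V,Z)$ is unchanged by taking further subsequences, which we do without comment.

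We use four standard facts. They follow from the monotonicity formula, Allard's compactness and regularity theorems, and the maximum principle (see \cite{All,S}).

\begin{itemize}
\item[(L1)] Let $U$ be open, and let $N_i$ be a union of components of $M_i\cap U$. A subsequence of $N_i$ converges to a stationary integral varifold $V'\le V$ in $U$. Its support is the set of limits in $U$ of points of $N_i$.
\item[(L2)] The set $\spt V\setminus Z$ is a smooth embedded minimal hypersurface. Near a compact connected two-sided part of it with multiplicity $Q$, the hypersurface $M_i$ consists of $Q$ disjoint graphs which converge smoothly. We call them \emph{sheets} and label them $1,\dots,Q$ by height.
\item[(L3)] Let $z\in Z\cap U$, and let $N_i$ be the component of $M_i\cap U$ containing the point $p_i$ above. Then $z\in\spt V'$, and near $z$ the varifold $V'$ is not a hyperplane of multiplicity one.
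\item[(L4)] Let $z\in Z$, and let $C=\lim\lambda_j(V-z)$ be a tangent cone. If $i(j)\to\infty$ fast enough, then along a subsequence $\lambda_j(M_{i(j)}-z)\to(C,Z')$ with $0\in Z'$. If $\spt V$ is a hyperplane near $z$, we can also arrange that each point of $Z'$ is a limit of points of $\lambda_j(Z-z)$.
\end{itemize}
For the last assertion, assume $j/\lambda_j\to0$. Take $i(j)$ so large that $\lambda_j(M_{i(j)}-z)$ has $|A|\le1$ at all points of $\B_j$ whose distance from $\lambda_j(Z-z)$ is at least $1/j$.

A limit is \emph{flat} if $\spt V$ is a nonempty finite union of parallel hyperplanes. For the rest of this section, $(V,Z)$ is a flat limit, $P$ is one of its hyperplanes, $Q\le\La$ is the multiplicity of $P$, and $L$ is any free subspace. Each $P^\xi$ is an affine space of dimension $n-\dim L$. Over compact subsets of $P^\xi\setminus Z$, the slice $M_i^\xi$ consists of $Q$ disjoint graphs in $y^{-1}(\xi)$. We write $q(a)$ for the point of $M_i^\xi$ over $q$ on the sheet $a$, suppressing $i$.

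\begin{lemma}\label{paths}
Each of the following holds along a subsequence.
\begin{itemize}
\item[(i)] Let $z\in Z\cap P$ and $q\in (P^\xi\cap\B_r(z))\setminus Z$. There are labels $a\ne b$ such that $q(a)$ and $q(b)$ are joined by a path in $M_i^\xi\cap\B_{3r/\de}(z)$.
\item[(ii)] Let $c$ be a path in $P^\xi$ with endpoints $q,q'\notin Z$, let $a$ be a label, and let $\ep>0$. There is a label $a'$ such that $q(a)$ and $q'(a')$ are joined by a path in $M_i^\xi$ lying in the $\ep$-neighborhood of $c$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Take $U=\B_r(z)$ and $N_i$ as in (L3). Being connected, $N_i$ stays close to $P$. By the constancy theorem its limit is $P\cap U$ with a constant multiplicity, which is at least two by (L3). So $N_i$ contains a path from $q(a)$ to $q(b)$ for some $a\ne b$. Since $|y-\xi|<2r$ on $U$, the image of this path under $\pi_\xi$ lies in $\B_{3r/\de}(z)$ by \eqref{speed}.

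(ii) Let $U$ be the $\de\ep/2$-neighborhood of $c$ in $\R^{n+1}$, and let $N_i$ be the component of $M_i\cap U$ containing $q(a)$. Its limit is nonzero and supported in the connected set $P\cap U$. By the constancy theorem the support is all of $P\cap U$. Hence $N_i$ contains some $q'(a')$, and we again apply $\pi_\xi$ to a path in $N_i$.
\end{proof}

Note that the path $c$ in (ii) is allowed to pass through $Z$.

\begin{lemma}\label{lipschitz}
For every $z\in Z\cap P$ and $\xi\in L$, there is $z'\in Z\cap P^\xi$ with $|z'-z|\le6\de^{-2}|\xi-y(z)|$.
\end{lemma}
\begin{proof}
We may assume $r=2|\xi-y(z)|/\de>0$. By Lemma \ref{product} applied to $P$, the ball $\B_r(z)$ meets $P^\xi$. Suppose that $Z$ misses $P^\xi\cap\overline{\B}_{3r/\de}(z)$. Then the part of $M_i^\xi\cap\B_{3r/\de}(z)$ near $P$ is contained in $Q$ disjoint graphs. This contradicts Lemma \ref{paths}(i).
\end{proof}

\begin{lemma}\label{sphere}
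Suppose that $\dim L=n-2$, that $Z\cap P\neq\emptyset$, and that $\sup_\xi\#(Z\cap P^\xi)<\infty$. Then $K$ contains a great $2$-sphere.
\end{lemma}
\begin{proof}
Choose $\xi_0$ for which $\#(Z\cap P^{\xi_0})$ is maximal. By Lemma \ref{lipschitz}, for $\xi$ near $\xi_0$ the set $Z\cap P^\xi$ has exactly one point near each point of $Z\cap P^{\xi_0}$, and these points are Lipschitz functions of $\xi$. By Rademacher's theorem there are $z\in Z\cap P$ and a linear subspace $T$ of dimension $n-2$ such that
\begin{equation}\label{tangent}
\dist(z'-z,T)=o(|z'-z|)\qquad\text{as }z'\to z\text{ in }Z\cap P.
\end{equation}
Suppose that a unit vector $w\perp T$ is not in $K$. Then the line $\R w$ is free. For each $s>0$, Lemma \ref{lipschitz} applied to this line gives $z_s\in Z\cap P$ with $\lan z_s-z,w\ran=s$ and $|z_s-z|\le Cs$. This contradicts \eqref{tangent}. Hence $T^\perp\cap\Sp^n\subset K$.
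\end{proof}

\section{Minimal hypersurfaces with slices of bounded genus}

In this section $L$ is a free subspace of dimension $n-2$, so that the slices are orientable surfaces. The genus of such a surface, or of an open subset of it, is half the rank of its intersection form. We say that a sequence $M_i$ has \emph{local genus at most $g$} if, for each $\xi\in L$ and $R>0$, the genus of $M_i^\xi\cap\B_R$ is at most $g$ for all large $i$.

\begin{lemma}\label{count}
Let $(V,Z)$ be a flat limit of a sequence of local genus at most $g$. Let $P$ be one of its hyperplanes, with multiplicity $Q$. If $P\not\subset Z$, then
$$\#(Z\cap P^\xi)<N:=3(2g+1)Q^3\qquad\text{for every }\xi\in L.$$
\end{lemma}
\begin{proof}
First fix $\xi$ with $P^\xi\not\subset Z$, and let $o\in P^\xi\setminus Z$. We claim that fewer than $N$ of the rays from $o$ in the plane $P^\xi$ meet $Z$.

Suppose that $N$ rays do. Let $z_j$ be the first point of $Z$ on the $j$-th ray, and put $I_j=[o,z_j]$. Let $D\subset P^\xi\setminus Z$ be a closed disk centered at $o$. Enclose the rays in thin closed sectors which meet only at $o$. The two sides of the $j$-th sector cut $\partial D$ at points $l_j,l_j'$, in counterclockwise order. Let $c_j$ be a path from $l_j$ to $l_j'$ which runs out along one side, crosses the sector beyond $z_j$, and returns along the other side. The paths $c_j$ are disjoint from all the segments $I_k$. Choose $\ep>0$ with
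\begin{equation}\label{eps}
3\ep<\min\Big\{\dist\Big(\bigcup_jc_j,\bigcup_kI_k\Big),\ \dist(D,Z)\Big\}.
\end{equation}

Apply Lemma \ref{paths}(i) at $z_j$, with $r=\de\ep/3$ and a point $q_j\in I_j\setminus\{z_j\}$ close to $z_j$. We obtain labels $a_j\ne b_j$ and a path $\sigma_j$ in $M_i^\xi$ from $o(a_j)$ to $o(b_j)$. This path follows $[o,q_j]$ on the sheet $a_j$, continues inside $\B_\ep(z_j)$, and returns along $[o,q_j]$ on the sheet $b_j$. By Lemma \ref{paths}(ii), there is also a path $\tilde c_j$ in $M_i^\xi$, within distance $\ep$ of $c_j$, from $l_j(a_j)$ to some $l_j'(a_j')$.

At least $3(2g+1)$ of the rays have the same triple $(a_j,b_j,a_j')=(a,b,a')$. Keep $3(2g+1)$ such rays, and renumber them counterclockwise. For $j\in J=\{1,4,\dots,6g+1\}$ define two loops in $M_i^\xi$. The loop $\alpha_j$ is $\sigma_j$ followed by the reverse of $\sigma_{j+2}$. The loop $\beta_j$ consists of
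\begin{itemize}
\item the path $\tilde c_j$;
\item the counterclockwise arc of $\partial D$ from $l_j'$ to $l_{j+1}'$, on the sheet $a'$;
\item the reverse of $\tilde c_{j+1}$;
\item the clockwise arc of $\partial D$ from $l_{j+1}$ to $l_j$, on the sheet $a$.
\end{itemize}
By \eqref{eps}, for large $i$ the loop $\beta_j$ can meet $\alpha_k$ only along its two circular arcs. Among the segments that we kept, the first arc crosses only $I_{j+1}$, which is not used by any $\alpha_k$ with $k\in J$. The second arc crosses only $I_j$, once and transversally, and it does so on the sheet $a$. Therefore, for $j,k\in J$,
$$\alpha_j\cdot\beta_j=\pm1,\qquad\alpha_k\cdot\beta_j=0\quad(k\ne j).$$
All these loops lie in a fixed ball $\B_R$. So the intersection form of $M_i^\xi\cap\B_R$ has rank at least $2g+1$. This contradiction proves the claim.

By the claim, $Z\cap P^\xi$ lies in finitely many rays. If it contained $N$ points, we could choose a new point $o\in P^\xi\setminus Z$ not collinear with any two of them, contrary to the claim. Hence $\#(Z\cap P^\xi)<N$. For any other $\xi'\in L$, Lemma \ref{lipschitz} now shows that $Z\cap P^{\xi'}$ is bounded. Thus $P^{\xi'}\not\subset Z$, and the same bound holds for $\xi'$.
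\end{proof}

Next we exclude the possibility that the curvature blows up on a whole hyperplane.

\begin{lemma}\label{zoom}
Let $\mathcal C\subset\cM(K,\La)$ be invariant under translations and dilations, and let $N\ge0$. Suppose that for every flat limit $(V,Z)$ of a sequence in $\mathcal C$, each of its hyperplanes $P$ satisfies either $P\subset Z$ or $\sup_\xi\#(Z\cap P^\xi)\le N$. Then the case $P\subset Z$ does not occur.
\end{lemma}
\begin{proof}
Fix an integer $N_0>\La N$, and put $\eta=\big(8N_0(1+6\de^{-2})\big)^{-1}$. Consider first a flat limit with $0\in\spt V$, none of whose hyperplanes lies in $Z$. Then
\begin{equation}\label{hole}
\B_{4\eta}(q)\cap Z=\emptyset\qquad\text{for some }q\in\spt V\text{ with }|q|\le1.
\end{equation}
Indeed, the slice $Z^0$ has at most $N_0$ points. Take $N_0+1$ equally spaced points on a unit segment from the origin in $(\spt V)^0$. One of them, $q$, has $\dist(q,Z^0)\ge1/(2N_0)$. Lemma \ref{lipschitz} then gives \eqref{hole}.

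Now suppose that $P\subset Z$ for some flat limit $M_i\to(V,Z)$, and choose this example so that the multiplicity $Q$ of $P$ is minimal. We may assume that $P=e^\perp$ for a unit vector $e$, and that no other hyperplane of $V$ meets $\B_4$. By varifold convergence, there are positive $\ep_i\to0$ with
$$\int_{M_i\cap\B_3}\big(1-\lan\nu,e\ran^2\big)\le\ep_i^2.$$
For large $i$ there is $p_i\in M_i\cap\B_1$ such that
\begin{equation}\label{good}
\int_{M_i\cap\B_s(p_i)}\big(1-\lan\nu,e\ran^2\big)\le\ep_is^n\qquad\text{for all }0<s\le1.
\end{equation}
In fact, by the Vitali covering lemma and \eqref{area}, the points of $M_i\cap\B_1$ which violate \eqref{good} have measure at most $5^n\La\omega_n\ep_i$.

Call $s\in(0,1]$ a \emph{regular scale} of $M_i$ if there is $q\in M_i\cap\B_s(p_i)$ with $|A|\le(\eta s)^{-1}$ on $M_i\cap\B_{\eta s}(q)$. All sufficiently small scales are regular, since $M_i$ is smooth. The supremum of the regular scales tends to zero, since $P\subset Z$. So we can choose regular scales $s_i\to0$ such that $2s_i$ is not regular. Let
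$$M_i'=s_i^{-1}(M_i-p_i)\to(V',Z').$$
By \eqref{good}, almost every tangent hyperplane of $V'$ is $e^\perp$. Stationarity then makes $V'$ invariant under translations along $e^\perp$. So $(V',Z')$ is a flat limit, and $0\in\spt V'$. Since $\cH^n(M_i\cap\B_1(p_i))\to Q\omega_n$, monotonicity shows that the multiplicities of $V'$ add up to at most $Q$.

If $V'$ has several hyperplanes, then each has multiplicity less than $Q$, and none lies in $Z'$ by the choice of $Q$. If $V'$ has only one hyperplane, then it does not lie in $Z'$, because $s_i$ is regular. In both cases \eqref{hole} applies to $(V',Z')$ and gives a point $q$. The curvature of $M_i'$ tends to zero on $\B_{3\eta}(q)$, and $M_i'\cap\B_2$ contains points converging to $q$. Hence $2s_i$ is regular for large $i$, a contradiction.
\end{proof}

By a \emph{rescaling} of $M$ we mean $\lambda(M-p)$ with $\lambda>0$ and $p\in\R^{n+1}$. Lemmas \ref{count}, \ref{zoom} and \ref{sphere}, applied to the set of rescalings of $M$, give the following.

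\begin{corollary}\label{finite}
Suppose that the slices of $M\in\cM(K,\La)$ have finite genus, and let $(V,Z)$ be a flat limit of rescalings of $M$. Then each slice of $Z$ is finite. If $K$ contains no great $2$-sphere, then $Z=\emptyset$.
\end{corollary}

We call $V$ a \emph{book} if $\spt V$ is a finite union of half-hyperplanes, the \emph{pages}, with a common boundary $E$. Here $E$ is a linear subspace of dimension $n-1$, the \emph{binding}.

\begin{lemma}\label{book}
Let $(V,Z)$ be a limit of a sequence of local genus at most $g$. Then $V$ cannot be a book whose binding equals $Z$.
\end{lemma}
\begin{proof}
Suppose that $V$ is a book with $E=Z$. We label each sheet by its page and its height. For $z\in E$, let $N_i(z)$ be the component of $M_i\cap\B_1(z)$ given by (L3). Its limit is a stationary sum of pages with integer multiplicities. If these multiplicities add up to at most two, then the limit is a hyperplane of multiplicity one, contrary to (L3). So $N_i(z)$ contains at least three sheets.

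\emph{Case 1: $y(E)=L$.} Then $E^0$ is a line, and each page meets $y^{-1}(0)$ in a half-plane bounded by $E^0$. By the pigeonhole principle, there are $m=4g+3$ points $z_j\in E^0$, at mutual distances at least $10/\de$, such that all $N_i(z_j)$ contain the same three sheets.

The set $\pi_0(N_i(z_j))$ is path connected, lies in $M_i^0\cap\B_{2/\de}(z_j)$, and meets each of these three sheets. On each of the three sheets, take a long arc in $M_i^0$ over a segment parallel to $E^0$ at distance $3/\de$ from it. These three arcs are disjoint and miss the balls $\B_{2/\de}(z_j)$. Join each $\pi_0(N_i(z_j))$ to each arc along the corresponding sheet, over a segment perpendicular to $E^0$. This produces in $M_i^0\cap\B_R$, for a fixed $R$, a subdivision of the complete bipartite graph $K_{3,m}$. By Euler's formula this graph has genus at least $(m-2)/4>g$, a contradiction.

\emph{Case 2: $y(E)\ne L$.} The hyperplane containing a page projects onto $L$. So $y(E)$ has codimension one in $L$, and each page projects onto one of the two half-spaces bounded by $y(E)$. Two of the sheets in $N_i(0)$ belong to pages with the same projection. Take $\xi$ in the interior of this half-space, so small that these pages meet $y^{-1}(\xi)$ inside $\B_1$. Then $\pi_\xi(N_i(0))$ joins two different sheets within a fixed bounded part of $M_i^\xi$. But $Z^\xi=\emptyset$, so on bounded sets $M_i^\xi$ consists of disjoint graphs, each belonging to a single sheet. This is again a contradiction.
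\end{proof}

\section{Regularity of limits of minimal hypersurfaces}

In $\R^4$, the bound on the genus can itself be derived from the Gauss image.

\begin{lemma}\label{genuszero}
Let $n=3$, and suppose that $K$ contains no great $2$-sphere. Let $M_i\to(V,Z)$, where $V$ is a book with binding $E$, possibly consisting of two opposite pages. Suppose that $Z\subset H$, where $H$ is either $E$ or one page. Then $M_i$ has local genus zero with respect to every free line $\R v$.
\end{lemma}
\begin{proof}
Call a vector $w\ne0$ free if the line $\R w$ is free. Consider the equivalence relation on free vectors generated by the following two relations:
\begin{itemize}
\item[(I)] $w$ and $w'$ are joined by a path of free vectors;
\item[(II)] $w$ and $w'$ have the same orthogonal projection to $E$, and it is nonzero.
\end{itemize}
The equivalence classes are open. So their projections, with the origin removed, are disjoint nonempty open subsets of $E\setminus\{0\}$. These subsets cover $E\setminus\{0\}$. Indeed, for $u\in E\setminus\{0\}$, the three-dimensional space $\R u\oplus E^\perp$ contains a free vector by the hypothesis on $K$. After perturbing it and multiplying it by a nonzero number, it projects to $u$. Since $E\setminus\{0\}$ is connected, there is only one class. Fix a finite chain of relations (I), (II) from $v$ to $-v$.

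Suppose that for some $\xi,R$ and infinitely many $i$, there are loops $\alpha,\beta$ in $M_i^\xi\cap\B_R$ with odd intersection number. Using Lemma \ref{product}, push $\beta$ into a nearby slice on which $\lan X,v\ran$ is larger, keeping it in $\B_R$. For a free vector $w$, put
$$U_w=M_i\cap\{\lan X,w\ran\ge R|w|\}.$$
This set misses $\beta$, and it is a deformation retract of $M_i$ by Lemma \ref{product}. So $H_*(M_i,U_w;\mathbb Z_2)=0$. Therefore there is a $2$-chain $c$ in $M_i$ with $\partial c-\alpha$ supported in $U_w$, and the intersection number
$$I(w)=c\cdot\beta\in\mathbb Z_2$$
does not depend on $c$. Taking for $c$ a cylinder over $\alpha$ in $M_i\cong M_i^\xi\times\R$, we find
\begin{equation}\label{jump}
I(v)=1,\qquad I(-v)=0.
\end{equation}
We can always choose $\partial c-\alpha$ in the open set $\{\lan X,w\ran>R|w|\}$. The same chain then serves for all nearby $w$. Thus $I$ is unchanged under (I).

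Let $w,w'$ be as in (II), with common projection $u$. Put $\kappa=|w-w'|$ and $d(X)=\dist(X,H)$. As $w-w'\perp E$, the function $\lan X,w-w'\ran$ does not change sign on $H$. Exchanging $w$ and $w'$ if necessary, we get
\begin{equation}\label{compare}
\lan X,w\ran\ge\lan X,w'\ran-\kappa\, d(X)\qquad\text{on }\R^4.
\end{equation}
Put $T=R|w|+R|w'|+\kappa+1$. By Lemma \ref{product} for the line $\R w'$, the loop $\alpha$ is homotopic in $M_i$ to a loop $\alpha'\subset\{\lan X,w'\ran=T\}$, which lies in a ball independent of $i$. Consider the maps
$$\Phi_s(X)=X+s\kappa\,(d(X)-1)_+\,u/|u|^2,\qquad0\le s\le1.$$
They preserve $d$ and each page, and they fix $\{d\le1\}$ pointwise. Using \eqref{compare}, we have
\begin{equation}\label{push}
\lan\Phi_s(X),w'\ran\ge\lan X,w'\ran,\qquad\lan\Phi_1(X),w\ran\ge\lan X,w'\ran-\kappa.
\end{equation}
Since $Z\subset H$, on bounded subsets of $\{d\ge1/2\}$ the hypersurface $M_i$ consists of sheets. Move the point over $X$ on such a sheet to the point over $\Phi_s(X)$ on the same sheet, and leave the remaining points fixed. This deforms $\alpha'$ within $M_i$, and the deformation differs from $\Phi_s$ by $o(1)$ as $i\to\infty$. By \eqref{push}, it stays in $U_{w'}$, hence misses $\beta$, and it ends in $U_w$. So $I(w)=I(w')$ for large $i$.

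Following the fixed chain, we get $I(v)=I(-v)$ for large $i$. This contradicts \eqref{jump}.
\end{proof}

\begin{theorem}\label{sheeting}
Let $K=-K\subset\Sp^3$ be a compact set containing no great $2$-sphere. If a sequence in $\cM(K,\La)$ converges as varifolds to a finite sum of parallel hyperplanes, with any multiplicities, then it converges smoothly on compact sets.
\end{theorem}
\begin{proof}
Since $K\ne\Sp^3$, there is a free line $L$. Let $(V,Z)$ be any flat limit, and let $P$ be one of its hyperplanes. Suppose that $\emptyset\ne Z\cap P\ne P$. Take $o\in P\setminus Z$, and let $z$ be a point of $Z\cap P$ nearest to $o$. By (L4), blowing up at $z$ gives a flat limit $(C,Z')$, supported on $P-z$, with
$$0\in Z'\subset\{X\in P-z:\ \lan X,o-z\ran\le0\}.$$
By Lemma \ref{genuszero}, the corresponding sequence has local genus zero. By Lemmas \ref{count} and \ref{sphere}, $K$ contains a great $2$-sphere, a contradiction.

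Hence either $P\subset Z$ or $Z\cap P=\emptyset$. Lemma \ref{zoom}, with $\mathcal C=\cM(K,\La)$ and $N=0$, excludes the first case.
\end{proof}

\noindent\textbf{Remark.} The condition on $K$ is optimal. If $K$ contains a great $2$-sphere and $\La\ge2$, then $\cM(K,\La)$ contains the product of a catenoid and a line. Its blow-downs converge to a double hyperplane, but not smoothly.

\medskip

We now apply Federer's dimension reduction (see \cite{S}), as in \cite{SS,D}. The \emph{spine} of a stationary cone is the subspace of translations which leave it invariant. A tangent cone at a point outside the spine has a strictly larger spine. Call a family $\cF$ of limits \emph{admissible} if
\begin{itemize}
\item[(F1)] whenever $(V,Z)\in\cF$ and $C$ is a tangent cone of $V$ at a point of $Z$, there is $Z'\ni0$ with $(C,Z')\in\cF$;
\item[(F2)] if $(V,Z)\in\cF$ and $\spt V$ is a hyperplane, then $Z=\emptyset$;
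\item[(F3)] no $(V,Z)\in\cF$ is a book whose binding equals $Z$.
\end{itemize}

\begin{lemma}\label{reduction}
Let $\cF$ be admissible, and let $(C,Z)\in\cF$, where $C$ is a cone and $Z\ne\emptyset$. Then the spine of $C$ has dimension at most $n-3$. If $n=3$, then $Z=\{0\}$.
\end{lemma}
\begin{proof}
Among all such pairs, take one whose spine $E$ has the largest dimension. Then $Z\subset E$ by (F1), and $\spt C$ is not a hyperplane by (F2). So $\spt C$ is singular at each point of $E$, and $Z=E$. If $\dim E=n-1$, then $C$ is a book, contrary to (F3). If $\dim E=n-2$, then $\spt C$ meets the unit $2$-sphere of $E^\perp$ in disjoint great circles. There can be only one, so $\spt C$ is a hyperplane, a contradiction. This proves the first assertion.

For $n=3$, a tangent cone at a point of $Z\setminus\{0\}$ would have a nontrivial spine. This is impossible by (F1) and the first assertion.
\end{proof}

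\section{Bernstein and Osserman type theorems}

In this section $M$ is a complete embedded minimal hypersurface with Euclidean volume growth, and $K$ is the closure of $\nu(M)\cup-\nu(M)$. A \emph{blow-down} of $M$ is a limit $(C,Z)$ of $R_i^{-1}M$ with $R_i\to\infty$. By the monotonicity formula, $C$ is a cone. We use the following known results.
\begin{itemize}
\item A closed embedded minimal hypersurface of a round sphere of dimension at least two is connected (Frankel \cite{Fr}).
\item A closed embedded minimal surface in $\Sp^3$ is a great sphere if it has genus zero (Almgren \cite{Alm}), and is congruent to the Clifford torus if it has genus one (Brendle \cite{Br}).
\item A proper minimal hypersurface in $\R^4$ which has the cone over the Clifford torus, with multiplicity one, as a tangent cone at infinity is similar to $\Sigma$ (Mazet \cite[Theorem 1]{Ma}).
\end{itemize}

\begin{lemma}\label{conical}
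Let $n=3$ and $K\ne\Sp^3$. Suppose that every blow-down $(C,Z)$ of $M$ has $Z\subset\{0\}$. Then $M$ is asymptotically conical, it has one end and finite topology, and each link has genus $b_1(M)$. If moreover $b_1(M)=0$, then $M$ is a hyperplane.
\end{lemma}
\begin{proof}
Fix a blow-down $R_i^{-1}M\to(C,Z)$. Then $S=\spt C\cap\Sp^3$ is a smooth closed connected embedded minimal surface, and $C$ has a constant multiplicity $Q$. Since all blow-downs converge smoothly away from the origin, $\lan X,\nu\ran/|X|\to0$ at infinity on $M$. So $|X|$ has no critical points on $M$ outside a ball. Hence $M$ is the interior of a compact manifold whose boundary consists of $Q$ copies of $S$.

Take $v\in\Sp^3\setminus K$, and put $F=M\cap v^\perp$. By Lemma \ref{product}, $M\cong F\times\R$ and $F$ is connected. The function $\lan X,v\ran$ has mean value zero on $S$, and it does not vanish identically because $v\notin K$. So it changes sign on each component of $M\cap\partial\B_{R_i}$ for large $i$. Thus $F$ is noncompact, $M$ has one end, and $Q=1$. Moreover,
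$$2-2\,\mathrm{genus}(S)=\chi(S)=2\chi(M)=2\chi(F)=2-2b_1(M).$$
If $b_1(M)=0$, then $S$ is a great sphere. So $M$ has density one at infinity, and it is a hyperplane by the monotonicity formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Here $K$ contains no great $2$-sphere. Let $\cF$ consist of all limits of sequences in $\cM(K,\La)$. Then (F1) holds by (L4), (F2) by Theorem \ref{sheeting}, and (F3) by Lemmas \ref{genuszero} and \ref{book}. Now apply Lemmas \ref{reduction} and \ref{conical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loop}]
The hypothesis means that there is a smooth path $w(s)$, $0\le s\le1$, in $\Sp^3\setminus K$ from some $v$ to $-v$. This path meets every great $2$-sphere, so Theorem \ref{dichotomy} applies. As above, $M\cong F\times\R$, where $F=M\cap v^\perp$ is a noncompact surface with $b_1(F)=b_1(M)<\infty$. We show that $b_1(F)\le1$.

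Let $\alpha,\beta$ be smooth loops in $F\cap\B_R$. Let $\phi^s_\tau$ be the flow of the field $Y_{w(s)}$ in \eqref{field}, formed for the line $\R w(s)$. It increases $\lan X,w(s)\ran$ by $\tau$. Hence
$$h(s,\cdot)=\phi^s_{3R}\circ\alpha$$
maps the annulus $[0,1]\times\Sp^1$ into $M\setminus\B_{2R}$, and $\lan h,v\ran=\pm3R$ on the two boundary circles. The preimage of a regular value of $\lan h,v\ran$ near zero separates these circles, so it contains an essential circle. By \eqref{speed}, the image of that circle under $\pi_0\circ h$ is a loop in $F\setminus\B_R$. Suitably oriented, this loop is freely homotopic to $\alpha$ in $M$, and hence in $F$. So $\alpha$ can be homotoped off $\beta$.

If $b_1(F)\ge2$, then $F$ has a complete hyperbolic metric with two closed geodesics crossing transversally. Such geodesics cannot be made disjoint by a homotopy. Therefore $b_1(M)\le1$. If $b_1(M)=0$, then $M$ is a hyperplane by Lemma \ref{conical}. If $b_1(M)=1$, then the link is a Clifford torus by \cite{Br}, and $M$ is similar to $\Sigma$ by \cite{Ma}.

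Conversely, write $\R^4=\R^2\times\R^2\ni(x',x'')$. The profile curve $(s,f)=(|x''|,|x'|)$ of $\Sigma$ leaves the axis $s=0$ orthogonally at a point with $f>0$. The angle $\vartheta$ between its tangent and the $s$-axis satisfies
$$\dot\vartheta=f^{-1}\cos\vartheta-s^{-1}\sin\vartheta$$
with respect to arc length. So $\vartheta$ stays in $[0,\pi/2)$, and it tends to $\pi/4$ at infinity. Hence the normals of $\Sigma$ stay away from the great circle $\{x'=0\}$, which projects to a non-contractible loop. The case of a hyperplane is clear.
\end{proof}

In Theorem \ref{main} the set $K$ may contain great spheres, so (F2) needs another argument. We use that the slices satisfy the convex hull property at large scales, although they are not minimal. Choose coordinates $X=(x,t)\in\R^3\times\R$ such that the $t$-axis is free, and take slices with respect to it.

\begin{lemma}\label{hull}
Let $M_i=R_i^{-1}M$ with $R_i\to\infty$. Let $D_i$ be nonempty compact subsurfaces of slices of $M_i$, all contained in a fixed ball. Suppose that $D_i\to D$ and $\partial D_i\to\Gamma$ in the Hausdorff sense, where $\Gamma=\emptyset$ if the boundaries are empty. Then $D$ lies in the convex hull of $\Gamma$. In particular, $\Gamma\ne\emptyset$.
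\end{lemma}
\begin{proof}
Otherwise there is a function $\psi(x)=\lan a,x\ran+\ep|x|^2$, with $\ep>0$, such that $\max_D\psi>\sup_\Gamma\psi$. By \eqref{speed}, this inequality persists when $D_i$ is replaced by its diffeomorphic image $\pi_{t_0}(D_i)$, for a fixed $t_0\ne0$ close to the level of $D$. So we may assume that all $D_i$ lie in $\{t=t_0\}$, and by symmetry that $t_0>0$.

Let $z=(x_0,t_0)$ maximize $\psi$ on $D$. Choose $r<t_0$ such that $\overline{\B}_{2r/\de}(z)$ misses $\Gamma$. By \eqref{speed}, for large $i$ the set
$$N_i=\{p\in M_i\cap\B_r(z):\ \pi_{t_0}(p)\in D_i\}$$
is a union of components of $M_i\cap\B_r(z)$. Let $V'$ be its limit as in (L1). Then $z\in\spt V'$ and $\spt V'\cap\{t=t_0\}\subset D$.

Since $V'$ is dominated by a cone with vertex at the origin, $X$ is tangent to $V'$ almost everywhere. The first variation formula for the field $\varphi X$ gives
$$\int\big(3\varphi+\lan X,\nabla\varphi\ran\big)\,d\|V'\|=0\qquad\text{for all }\varphi\in C^1_c(\B_r(z)).$$
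So $\spt V'$ is locally invariant under dilations. Thus $(t_0x/t,t_0)\in D$ for all $(x,t)\in\spt V'$ near $z$. It follows that the function
$$f(x,t)=t\big(\psi(t_0x/t)-\psi(x_0)\big)-|X-z|^4$$
has a strict local maximum on $\spt V'$ at $z$, with $f(z)=0$.

The Hessian of $f$ at $z$ is that of $\ep t_0^2|x|^2/t$, which is positive semidefinite of rank three. So near $z$ the trace of the Hessian of $f$ on every hyperplane is positive. For small $\kappa>0$, the field $(f+\kappa)_+^2\nabla f$, cut off outside a small ball about $z$, has nonnegative tangential divergence on $\spt V'$. This divergence is positive near $z$, which contradicts the stationarity of $V'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since the Gauss image is not dense, there is a free line, which we take as the $t$-axis. By Lemma \ref{product}, the slices of $M$ are connected orientable surfaces with $b_1=0$. They are not compact, by Lemma \ref{hull} applied to $D_i=R_i^{-1}M^0$. So they are diffeomorphic to $\R^2$.

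For a rescaling $M'$ of $M$ and $R>0$, put
$$\mu(M',R)=\sup\big(\diam D-\diam\partial D\big),$$
where $D$ runs over the closed disks in slices of $M'$ with $\partial D\subset\B_R$. Diameters are taken in $\R^4$. Let $\cF$ be the family of limits of those sequences $M_i$ of rescalings of $M$ which satisfy
\begin{equation}\label{tame}
\mu(M_i,R)\to0\qquad\text{for every }R>0.
\end{equation}

Every blow-down belongs to $\cF$. To see this, let $D_i$ be disks in slices of $R_i^{-1}M$ with $\partial D_i\subset\B_R$, and put $\rho_i=\max_{D_i}|X|$. If $\rho_i\to\infty$ along a subsequence, then the disks $\rho_i^{-1}D_i$ contradict Lemma \ref{hull}, with $\Gamma=\{0\}$. So $\rho_i$ is bounded, and the same lemma gives $\diam D_i-\diam\partial D_i\to0$.

We claim that $\cF$ is admissible. Since
$$\mu\big(\lambda(M_i-z),R\big)\le\lambda\,\mu\big(M_i,|z|+R/\lambda\big),$$
the diagonal sequence in (L4) can be chosen to satisfy \eqref{tame}. This gives (F1). Lemma \ref{book} with $g=0$ gives (F3).

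For (F2), let $M_i\to(V,Z)$ satisfy \eqref{tame}, with $\spt V$ a hyperplane $P$. Suppose that $z\in Z\cap P^\xi$ for some $\xi$. By Corollary \ref{finite}, there is $r>0$ such that $z$ is the only point of $Z\cap P^\xi$ in $\overline{\B}_{5r}(z)$. Take $q\in P^\xi$ with $0<|q-z|<\de r/6$. By Lemma \ref{paths}(i), there are labels $a\ne b$ and a path $\sigma$ from $q(a)$ to $q(b)$ in $M_i^\xi\cap\B_{r/2}(z)$.

The sheets are defined over the annulus $\{|q-z|\le|X-z|\le5r\}$ of $P^\xi$. Let $\gamma_i$ be the simple closed curve on the sheet $a$ over the circle of radius $r$. It bounds a disk $D_i$ in $M_i^\xi\cong\R^2$. Consider two paths which leave $\gamma_i$ on opposite sides. The first runs radially outward on the sheet $a$ up to radius $5r$. The second runs radially inward to $q(a)$, follows $\sigma$, and then runs radially outward on the sheet $b$ up to radius $5r$. Neither path meets $\gamma_i$ again, so one of them lies in $D_i$. Hence
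$$\liminf_{i\to\infty}\diam D_i\ge4r,\qquad\text{whereas}\qquad\diam\gamma_i\to2r.$$
This contradicts \eqref{tame} and proves (F2).

By Lemma \ref{reduction}, every blow-down of $M$ has $Z\subset\{0\}$. By Lemma \ref{conical}, $M$ is a hyperplane.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alldim}]
We may assume that $L'=\{x_1=x_2=0\}$ is free. By Lemma \ref{product}, $M\cong\Gamma\times\R^{n-1}$, where $\Gamma$ is a connected embedded curve in the $(x_1,x_2)$-plane. The nonzero vector $(\nu_1,\nu_2)$ is normal to $\Gamma$. If $\Gamma$ is closed, then this vector takes every direction, and the second alternative holds.

Otherwise $M\cong\R^n$. Choose $L\subset L'$ of dimension $n-2$. The slices of $M$ with respect to $L$ are simply connected, so they have genus zero. Also $K$ contains no great $2$-sphere, because each great $2$-sphere meets $L'$. By (L4), Corollary \ref{finite} and Lemma \ref{book}, the family $\cF$ of all limits of rescalings of $M$ is admissible.

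Suppose that some cone $(C,Z)\in\cF$ has $Z\ne\emptyset$, and choose one whose spine $E$ has the largest dimension. Then $Z\subset E$ by (F1), and $\dim E\le n-3$ by Lemma \ref{reduction}. So $S=\spt C\cap E^\perp\cap\Sp^n$ is a smooth closed connected embedded minimal hypersurface of the unit sphere of $E^\perp$.

We finish with Solomon's argument \cite{So}. Since $M$ is simply connected, $(\nu_1,\nu_2)=\rho(\cos\theta,\sin\theta)$ for real functions $\rho>0$ and $\theta$ on $M$. A sheet over $S$ converges smoothly, so the normal of $S$ can be written in the same way. From $\Delta_S\nu=-|A_S|^2\nu$ we get
$$\mathrm{div}_S(\rho^2\nabla\theta)=0,\qquad\Delta_S\rho=\rho|\nabla\theta|^2-|A_S|^2\rho.$$
The first equation shows that $\theta$ is constant. Integrating the second one then gives $A_S=0$. So $\spt C$ is a hyperplane, which contradicts (F2).

Therefore a blow-down $R_i^{-1}M\to(C,Z)$ has $Z=\emptyset$. Then $R_i\sup_{M\cap\B_{R_i}}|A|$ is bounded. Letting $i\to\infty$ gives $A\equiv0$, so $M$ is a hyperplane.
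\end{proof}

\end{document}
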